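\documentclass[12pt]{amsart}
\usepackage{amssymb,a4wide}

\def\sm{\smallsetminus}
\def\CC{{\mathbb C}}
\def\EE{{\mathbb E}}
\def\RR{{\mathbb R}}
\def\ZZ{{\mathbb Z}}
\def\sS{{\mathcal S}}
\def\one{{\mathbf 1}}
\def\hw{\widehat{w}}
\def\eps{\varepsilon}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Hyperplane walks and approximate counting]{Hyperplane walks,
Shearer's region and lattice animals}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
Some counting problems are governed by a recursion with one unknown for each
subset of a finite set. When the unknowns are the eigenvalues of a few walks on
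the Boolean arrangement, the recursion can be run for all subsets at once by
keeping a small random sample of the faces of each walk. We use this to locate
the boundary of Shearer's region, which is the exact range of validity of the
Lov\'asz local lemma, and to approximate the independence polynomial in every
zero-free polydisc about the origin. The graph is arbitrary and the running time
is polynomial in the inverse distance to the boundary. The same method counts
polyominoes and polycubes approximately, and samples them almost uniformly, in
polynomial time.
\end{abstract}

\maketitle

\section{Introduction}
\label{sec:intro}

A random walk on the chambers of the Boolean arrangement in $\RR^n$ has $2^n$
eigenvalues, each of which is a sum of face weights \cite{BHR, BD}. Athanasiadis
and Diaconis \cite{AD} showed that such a walk, observed on a subarrangement, is
a walk of the same kind which inherits its eigenvalues from the parent. Their aim
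was to analyze given Markov chains. Here the formula for the eigenvalues is used to
compute. We encode a table of $2^n$ unknowns as the spectrum of one walk, and a
step of a recursion as a function of such walks. A small random sample of faces
retains the entire spectrum approximately, and the functions we use respect this
approximation. Two problems will accompany us through the paper.

\begin{example}[Shearer's Region] \label{ex:shearer}
Suppose that $n$ events have dependency graph $G$ and probabilities at most
$p_1,\dots,p_n$. Shearer \cite{Sh} determined the set $\sS$ of vectors $p$ for
which this information guarantees that all the events can be avoided. Scott and
Sokal \cite{SS} showed that $p \in \sS$ exactly when the independence polynomial
of $G$ has no zero in the polydisc $|z_v| \le p_v$. The criterion involves $2^n$
alternating sums, and deciding it exactly is $\#$P-hard \cite{HSV}. It is therefore
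natural to allow a slack $\alpha > 0$. One asks to distinguish $(1+\alpha)p \in
\sS$ from $p \notin \sS$ and, in the first case, to evaluate the polynomial in the
polydisc with relative error $\eps$.

For graphs of maximum degree $\Delta$, Harvey, Srivastava and Vondr\'ak \cite{HSV}
evaluate the polynomial deterministically in time
$(n/\eps\alpha)^{O(\log \Delta/\sqrt{\alpha})}$ and deduce a subexponential test
for membership. They show that the exponent $1/\sqrt{\alpha}$ is inherent in their
method and leave open whether another method can remove it. We show that a
randomized one can. Both tasks are carried out in time polynomial in $n$,
$1/\alpha$ and $1/\eps$, with no assumption on the degrees (Theorems
\ref{thm:poly} and \ref{thm:radius}). \qed
\end{example}

In the second problem the exponentially many unknowns are auxiliary, and only
one of them is wanted in the end.

\begin{example}[Polyominoes] \label{ex:animals}
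Let $a_n$ be the number of connected $n$-element subsets of $\ZZ^d$, up to
translation. These are the polyominoes for $d=2$, the polycubes for $d=3$ and the
lattice animals in general. They have been enumerated by transfer matrices
\cite{Je} and simulated extensively \cite{HNG, JM}, but to our knowledge no method
has been proved to approximate $a_n$, or to produce a nearly uniform animal, in
time polynomial in $n$. We give such a method for every fixed $d$ (Theorem
\ref{thm:animals}). It also estimates Klarner's constant $\lim a_n^{1/n}$ to within
$\eps$ in time polynomial in $1/\eps$. \qed
\end{example}

Section \ref{sec:back} recalls what is needed about hyperplane walks and about the
two examples, and discusses earlier algorithms. Section \ref{sec:main} defines a
class of operations on faces, which includes the subarrangement map, and studies
recursions built from these operations. Its conclusion is that the
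total effect of sampling is at most the effect of adding a small weight to the
identity face at each step of the exact recursion.

It then remains to bound the effect of this added weight. For Example
\ref{ex:shearer} it amounts to a small increase of $p$, which the slack absorbs;
this is done in Section \ref{sec:appA}. For Example \ref{ex:animals} it amounts
to pruning an animal, and is controlled in Section \ref{sec:appB} by the inequality
$a_i a_j \le a_{i+j}$. Section \ref{sec:trees} extends the latter results to
lattice trees and records what remains open.

\section{Background}
\label{sec:back}

The facts in this section are known, or are small variants of known facts. Short
proofs of the estimates are included, since we need them in a specific form. We
write $[n] = \{1,\dots,n\}$.

\subsection{Hyperplane walks}
\label{sec:hyper}

Let $E$ be a finite set. The Boolean arrangement in $\RR^E$ consists of the
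coordinate hyperplanes, and its chambers are indexed by $\{-,+\}^E$. We use only
the faces of the positive orthant, and identify such a face with the set $F
\subseteq E$ of its positive coordinates. The face $F$ acts on a chamber by
changing the signs in $F$ to $+$. The product of two faces is their union, the
identity is $\varnothing$, and $F$ lies in the intersection subspace $\RR^U$ if
and only if $F \subseteq U$. For $f: 2^E \to \CC$ and $U \subseteq E$ put
\begin{equation} \label{eq:lambda}
\lambda_U(f) \ = \ \sum_{F \subseteq U} f(F).
\end{equation}
A nonnegative function $w$ on $2^E$ is called a \emph{weight}. Its \emph{mass} is
$\|w\| = \lambda_E(w)$. The unit mass at $F$ is denoted by $\delta_F$. A weight of
mass one defines a hyperplane walk, which at each step acts by a face drawn from
$w$. Part (i) below is from \cite{BHR}, and part (ii) is a special case of the
results of \cite[Section 3]{AD}.

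\begin{theorem} \label{thm:AD}
Let $w$ be a weight of mass one.
\begin{itemize}
\item[(i)] The eigenvalues of the walk are the numbers $\lambda_U(w)$ for $U
\subseteq E$.
\item[(ii)] For $B \subseteq E$, the signs in $B$ evolve as the hyperplane walk
whose weight $w^*$ is the image of $w$ under $F \mapsto F \cap B$. Moreover,
$\lambda_U(w^*) = \lambda_{U \cup (E \sm B)}(w)$ for $U \subseteq B$.
\end{itemize}
\end{theorem}

The last equality holds because the faces which are mapped into a given subspace
are themselves exactly the faces of a subspace. The proof of (i) in \cite{AD} uses
a companion fact: a product of faces lies in a subspace if and only if every
factor does. This fact and the formula in (i) are what we take from the theory; no estimate
of mixing times will be needed. We call the numbers $\lambda_U(w)$ eigenvalues
whatever the mass of $w$.

\subsection{Examples}
\label{sec:ex}

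We now fix notation for the two problems of the introduction.

\medskip
\noindent
\textbf{A. The independence polynomial}. Let $G$ be a simple graph on $V = [n]$,
and let $\Gamma(v)$ consist of $v$ and its neighbors. For $U \subseteq V$ let
$$ Z_U(z) \ = \ \sum_{S} \ \prod_{v \in S} z_v, \qquad Q_U(x) \ = \ Z_U(-x), $$
where $S$ ranges over the independent subsets of $U$. The following is due to
Shearer \cite{Sh} and Scott and Sokal \cite{SS}.

\begin{theorem} \label{thm:SS}
For $p \in [0,\infty)^V$ the following are equivalent.
\begin{itemize}
\item[(i)] $Q_U(p) > 0$ for every $U \subseteq V$.
\item[(ii)] $Z_V(z) \ne 0$ for every $z \in \CC^V$ with $|z_v| \le p_v$ for all $v$.
\item[(iii)] If events $B_v$ satisfy $P(B_v) \le p_v$, and each $B_v$ is
independent of the family $(B_u)_{u \notin \Gamma(v)}$, then with positive
probability none of them occurs.
\end{itemize}
\end{theorem}

These vectors form \emph{Shearer's region} $\sS$. It is relatively open by (i)
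and closed under decreasing coordinates by (ii). For $p$ with positive coordinates
let
$$ \tau_* \ = \ \tau_*(p) \ = \ \sup \, \{\tau \ge 0: \tau p \in \sS\}. $$
Thus $\tau p \in \sS$ if and only if $\tau < \tau_*$. The union bound in (iii)
and the case $|U|=1$ of (i) give
\begin{equation} \label{eq:range}
\frac{1}{\sum_v p_v} \ \le \ \tau_* \ \le \ \frac{1}{\max_v p_v} \ \le \
\frac{n}{\sum_v p_v}.
\end{equation}

Our unknowns are the $n2^n$ ratios $Y_{v,U} = Q_{U \sm \{v\}}/Q_U$. For a given
$v$, list $\Gamma(v)$ as $u_1 < \cdots < u_r$ and put $A_j =
\{u_1,\dots,u_{j-1}\}$. For $v \in U$ we have
\begin{equation} \label{eq:del}
Q_U \ = \ Q_{U \sm \{v\}} - x_v \, Q_{U \sm \Gamma(v)}.
\end{equation}
Dividing by $Q_U$ and telescoping, we obtain for all $v$ and $U$
\begin{equation} \label{eq:rec}
Y_{v,U} \ = \ 1 + \one_{v \in U} \ x_v \prod_{j=1}^r Y_{u_j, U \sm A_j}.
\end{equation}
Recursions of this kind underlie \cite{HSV, SS, We}. Let $y^t_{v,U}$ be the
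polynomials obtained by iterating (\ref{eq:rec}) $t$ times from $y^0_{v,U} = 1$.
Estimates like the following are used in \cite{HSV, KS, SS}.

\begin{lemma} \label{lem:Y}
Let $0 < \tau < \tau_*$ and let $x \in \CC^V$ satisfy $|x_v| \le \tau p_v$ for
all $v$.
\begin{itemize}
\item[(i)] The Taylor series of $Y_{v,U}$ converges absolutely at $x$. The
coefficients of $y^t_{v,U}$ are nonnegative, are at most those of $Y_{v,U}$, and
agree with them in degrees at most $t$.
\item[(ii)] We have $1 \le Y_{v,U}(\tau p) \le \tau_*/(\tau_* - \tau)$ and
$|Y_{v,U}(x)| \ge 1/2$.
\item[(iii)] We have $Q_V(\tau_* p) = 0$ and
$$ \frac{\tau}{\tau_* - \tau} \ \le \ \sum_{v \in V} \big( Y_{v,V}(\tau p) - 1
\big) \ \le \ \frac{n\tau}{\tau_* - \tau}. $$
\end{itemize}
\end{lemma}
\begin{proof}
The polynomial $Q_U$ arises from $Q_V$ by setting some variables to zero. Hence
it has no zero in the closed polydisc, which gives the convergence. The
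coefficients of $y^t_{v,U}$ increase with $t$, and the factor $x_v$ in
(\ref{eq:rec}) shows that each iteration makes one more degree correct. This
proves (i), and with it $Y_{v,U}(\tau p) \ge 1$.

In (ii) we may assume that $v \in U$. By (\ref{eq:del}), the function $h = 1 -
1/Y_{v,U}$ equals $x_v Q_{U \sm \Gamma(v)}/Q_{U \sm \{v\}}$, which is $x_v$ times
a product of ratios $Y$. So $h$ has nonnegative coefficients and no constant
term, and $h(\tau p)/\tau$ is nondecreasing. Since $h(\tau p) < 1$ for all $\tau <
\tau_*$, we get $|h(x)| \le h(\tau p) \le \tau/\tau_*$. Both remaining bounds follow.

For (iii) let $f(\tau) = Q_V(\tau p)$. By (ii), $0 < f(\tau) \le Q_U(\tau p)$ for
all $U$ and $\tau < \tau_*$. Some $Q_U$ vanishes at $\tau_* p$, so $f(\tau_*) = 0$.
By (\ref{eq:del}), $\partial Q_U/\partial x_v = -Q_{U \sm \Gamma(v)}$ for $v \in
U$. It follows that the sum in (iii) equals $-\tau f'(\tau)/f(\tau)$ and that $f''
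\ge 0$ on $[0,\tau_*]$. Convexity gives $0 \ge f(\tau) + f'(\tau)(\tau_* - \tau)$,
which is the lower bound. The upper bound follows from (ii).
\end{proof}

\medskip
\noindent
\textbf{B. Lattice animals}. Fix $d \ge 2$. An \emph{animal} is a finite nonempty
subset of $\ZZ^d$ which is connected in the nearest neighbor graph. Its points are
called cells. It is \emph{rooted} if it contains $0$, so there are $k a_k$ rooted
animals with $k$ cells. We set $a_0 = 1$. Part (i) below is Klarner's inequality
\cite{Kl}. Splitting arguments like that in part (iii) appear in \cite{Bui, Ma}.

\begin{lemma} \label{lem:a}
The numbers $a_k$ have the following properties.
\begin{itemize}
\item[(i)] $a_i a_j \le a_{i+j}$. Hence $\kappa_d = \lim a_k^{1/k}$ exists and
equals $\sup a_k^{1/k}$.
\item[(ii)] $a_{k+1} \le 2dk \, a_k$ for $k \ge 1$.
\item[(iii)] Let $C = 2d(8d)^3$. For every $m \ge 1$ we have
$\kappa_d \le \max_{m \le k \le 4dm} (C k^3 a_k)^{1/k}$.
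\end{itemize}
\end{lemma}
\begin{proof}
Given two animals, translate the second so that its lexicographically first cell
is the last cell of the first plus $(1,0,\dots,0)$. The first $i$ cells of the
union recover the pair, which proves (i). For (ii), remove a leaf of a spanning
tree.

A spanning tree of an animal with $k \ge 2$ cells has degrees at most $2d$.
Cutting off the largest branch at a centroid splits the animal into two, of sizes
$i$ and $k-i$ with $k/4d \le i \le k/2$. Two given animals can be joined in at
most $2dk^2$ ways. Hence $a_k \le 2dk^3 a_i a_{k-i}$ for some $i$ in this range.
Since $i(k-i) \ge k^2/8d$, the numbers $b_k = Ck^3a_k$ satisfy $b_k \le b_i
b_{k-i}$. If $k > 4dm$, then both parts have more than $m$ cells. By induction,
$b_k^{1/k}$ is at most the maximum in (iii) for all $k \ge m$.
\end{proof}

The constant $\kappa_2$ is believed to be about $4.06$ \cite{Je}. See \cite{BRS,
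BS} for the bounds $4.0025 \le \kappa_2 \le 4.5252$.

\subsection{Approximation schemes}
\label{sec:schemes}

Real inputs are rational, and complex inputs have rational real and imaginary
parts. The parameters $\alpha, \eps, \delta$ lie in $(0,1]$, and $\delta$ without a
subscript is a failure probability. Our algorithms may draw an integer uniformly
from a given range. This is simulated with fair coins by rejection; stopping after
polynomially many attempts changes the law of the output by an exponentially
small amount.

Besides correlation decay \cite{HSV, We}, the independence polynomial can be
approximated by truncating the Taylor series of its logarithm \cite{PR}. This
takes polynomial time when both the degree and the slack are fixed. The
coefficients of $1/Q_V$ count heaps of pieces \cite{CF, Vi} or, up to factorials,
acyclic orientations of graphs obtained from $G$ by replacing vertices with cliques.
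The recent approximation schemes for no-broken-circuit bases \cite{N1, N2} thus
apply to any one of these exponentially many coefficients. We do not use them.

Carrying a population of samples through a recursion is a well established idea.
It occurs in ``go with the winners'' algorithms \cite{AV}, in simulations of
animals \cite{HNG}, and in the approximation schemes of Arenas, Croquevielle,
Jayaram and Riveros for word and tree automata \cite{ACJR1, ACJR2}. Those schemes
are the closest in spirit to ours, since they also reuse one sample for
exponentially many queries. Lemma \ref{lem:sample} below is the standard sampling
argument, of the kind used to sketch coverage functions \cite{BDF}. Our
contribution is the encoding of the two problems and the control of the
accumulated error.

\section{Main results}
\label{sec:main}

In this section we define the functions of walks which may appear in a recursion,
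show that a walk can be shortened without disturbing its spectrum, and compare
the shortened recursion with the exact one.

Let $\phi$ be a partially defined map from $(2^E)^r$ to $2^E$. We call $\phi$
\emph{admissible} if the following holds for every $U \subseteq E$, every index
$i$ and every choice of the faces $F_j$ with $j \ne i$: the set
$$ \{ F_i \subseteq E : \ \phi(F_1,\dots,F_r) \text{ is defined and is contained
in } U \} $$
is either empty or equal to $2^{U'}$ for some $U' \subseteq E$. The subarrangement
map $F \mapsto F \cap B$ and the product of faces are the two basic examples. We
extend $\phi$ multilinearly to functions $f_j: 2^E \to \CC$ by
$$ \phi(f_1,\dots,f_r) \ = \ \sum f_1(F_1) \cdots f_r(F_r) \,
\delta_{\phi(F_1,\dots,F_r)}, $$
the sum being over the domain of $\phi$. The case $r = 0$ gives a fixed unit mass.

For a function $f$ and a weight $h$, write $f \preceq h$ if $|\lambda_U(f)| \le
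\lambda_U(h)$ for every $U \subseteq E$. This relation is transitive and
compatible with sums. It is implied by the pointwise inequality $|f| \le h$, but
is much weaker. The next statement is analogous to Theorem \ref{thm:AD} (ii).

\begin{proposition} \label{prop:mono}
Let $\phi$ be admissible. Suppose that $f_i \preceq h_i$ for one index $i$ and
that $|f_j| \preceq h_j$ for all $j \ne i$. Then $\phi(f_1,\dots,f_r) \preceq
\phi(h_1,\dots,h_r)$.
\end{proposition}
\begin{proof}
Fix $U$ and expand $\lambda_U(\phi(f_1,\dots,f_r))$ over the faces $F_j$ with
$j \ne i$. By admissibility, each term is either absent or has the form
$\lambda_{U'}(f_i) \prod_{j \ne i} f_j(F_j)$, where $U'$ depends only on $U$ and
on these faces. Taking absolute values gives
$$ \phi(f_1,\dots,f_r) \ \preceq \ \phi(|f_1|,\dots,|f_{i-1}|, h_i,
|f_{i+1}|,\dots,|f_r|). $$
All arguments on the right are weights. The same step replaces each $|f_j|$ by
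$h_j$ in turn.
\end{proof}

To allow complex coefficients, we define a \emph{marked weight} to be a pair
$(w,w')$, where $w$ is a weight and $w': 2^E \to \CC$ satisfies $|w'| \le w$. We
say that a marked weight $(\hw,\hw')$ is \emph{$\eta$-close} to a marked weight
$(\mu,\mu')$ if
\begin{equation} \label{eq:close}
|\lambda_U(\hw) - \lambda_U(\mu)| \le \eta \|\mu\| \quad \text{and} \quad
|\lambda_U(\hw') - \lambda_U(\mu')| \le \eta \|\mu\|
\end{equation}
for every $U \subseteq E$. All eigenvalues of $\delta_\varnothing$ equal one, so
this means that $\hw - \mu$ and $\hw' - \mu'$ are both $\preceq \eta \|\mu\|
\delta_\varnothing$.

\begin{lemma} \label{lem:sample}
Let $(\mu,\mu')$ be a marked weight with $\mu \ne 0$. Let $(F_i,\zeta_i)$ for
$1 \le i \le N$ be independent random pairs, with $\zeta_i \in \CC$ and $|\zeta_i|
\le 1$, such that
$$ P(F_i = F) = \mu(F)/\|\mu\|, \qquad \EE \, [\zeta_i \one_{F_i = F}] =
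\mu'(F)/\|\mu\| $$
for every face $F$. Put
$$ \hw \ = \ \frac{\|\mu\|}{N} \sum_{i=1}^N \delta_{F_i}, \qquad
\hw' \ = \ \frac{\|\mu\|}{N} \sum_{i=1}^N \zeta_i \, \delta_{F_i}. $$
Then $\EE \hw = \mu$. If $N \ge 4\eta^{-2} (|E| + \log(6/\delta))$, then
$(\hw,\hw')$ is $\eta$-close to $(\mu,\mu')$ with probability at least $1-\delta$.
\end{lemma}
\begin{proof}
The first assertion is clear. For fixed $U$, apply Hoeffding's inequality to
$\one_{F_i \subseteq U}$ and to the real and imaginary parts of $\zeta_i \one_{F_i
\subseteq U}$. Each of the three averages is within $\eta/\sqrt{2}$ of its mean,
except with probability at most $2e^{-N\eta^2/4}$. Now sum over the $2^{|E|}$ sets
$U$.
\end{proof}

A \emph{system} is a finite sequence of equations
\begin{equation} \label{eq:system}
w_g \ = \ \Phi_g(w), \qquad g = 1, 2,\dots,M,
\end{equation}
where $\Phi_g(w)$ is a finite sum of terms $c \, \phi(w_{g_1},\dots,w_{g_r})$ with
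$c \ge 0$, $\phi$ admissible and $g_1,\dots,g_r < g$. It determines weights
$w_1,\dots,w_M$. We also fix, for each term, a complex number $c'$ with $|c'| \le
c$. Using these coefficients instead gives maps $\Phi'_g$ and a solution $w'_g$,
with $|w'_g| \le w_g$.

An \emph{$\eta$-approximate solution} is a sequence of marked weights
$(\hw_g,\hw'_g)$, each of which is $\eta$-close to $(\Phi_g(\hw),
\Phi'_g(\hw'))$. When no marks are mentioned, we take $c' = c$ and $\hw'_g =
\hw_g$. Approximate solutions with small supports are produced by applying Lemma
\ref{lem:sample} at each step, conditionally on the earlier steps. The following
theorem bounds their error.

\begin{theorem} \label{thm:main}
Consider a system (\ref{eq:system}) and numbers $s_g \ge 0$. Define weights
$w^+_g$ by
\begin{equation} \label{eq:plus}
w^+_g \ = \ \Phi_g(w^+) + s_g \, \delta_\varnothing,
\end{equation}
and assume that $\eta \|w^+_g\| \le s_g$ for every $g$. Then every
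$\eta$-approximate solution has the following properties.
\begin{itemize}
\item[(i)] $\hw_g \preceq w^+_g$ for every $g$. In particular, $\|\hw_g\| \le
\|w^+_g\|$.
\item[(ii)] For every $g$ and every $U \subseteq E$,
$$ |\lambda_U(\hw'_g) - \lambda_U(w'_g)| \ \le \ \|w^+_g\| - \|w_g\|. $$
\end{itemize}
\end{theorem}
\begin{proof}
Assume that (i) holds for all indices less than $g$. Proposition \ref{prop:mono}
gives $\Phi_g(\hw) \preceq \Phi_g(w^+)$, and hence $\eta \|\Phi_g(\hw)\| \le \eta
\|w^+_g\| \le s_g$. By (\ref{eq:close}),
\begin{equation} \label{eq:step}
\hw_g - \Phi_g(\hw) \ \preceq \ s_g \delta_\varnothing, \qquad
\hw'_g - \Phi'_g(\hw') \ \preceq \ s_g \delta_\varnothing.
\end{equation}
The first relation yields $\hw_g \preceq \Phi_g(w^+) + s_g \delta_\varnothing =
w^+_g$. This proves (i).

Since the coefficients $c$ are nonnegative, each $D_g = w^+_g - w_g$ is a weight.
We show by induction that $e_g = \hw'_g - w'_g$ satisfies $e_g \preceq D_g$. This
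implies (ii), because $\lambda_U(D_g) \le \|D_g\|$. Consider one term of $\Phi_g$,
and number its arguments $1,\dots,r$ for simplicity. By (i) we have $|\hw'_j| \le
\hw_j \preceq w^+_j$, and we know that $|w'_j| \le w_j$. Multilinearity and
Proposition \ref{prop:mono} now give
\begin{eqnarray*}
\phi(\hw'_1,\dots,\hw'_r) - \phi(w'_1,\dots,w'_r)
&=& \sum_{i=1}^r \phi(\hw'_1,\dots,\hw'_{i-1}, e_i, w'_{i+1},\dots,w'_r) \\
&\preceq& \sum_{i=1}^r \phi(w^+_1,\dots,w^+_{i-1}, D_i, w_{i+1},\dots,w_r) \\
&=& \phi(w^+_1,\dots,w^+_r) - \phi(w_1,\dots,w_r).
\end{eqnarray*}
Multiply the left side by $c'$ and the right side by $c$, and sum over the terms.
We obtain $\Phi'_g(\hw') - w'_g \preceq \Phi_g(w^+) - w_g$. Adding the second
relation in (\ref{eq:step}) gives $e_g \preceq D_g$.
\end{proof}

\begin{remark}
The weight $\hw_g$ is usually far from $w_g$ in total variation, since it sees
only $N$ of exponentially many faces. Only its spectrum is accurate, and
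admissibility guarantees that nothing else is ever read. The numbers $s_g$ and the
weights $w^+_g$ occur only in the analysis, so an algorithm need not know them.
\qed
\end{remark}

\section{Applications to the independence polynomial}
\label{sec:appA}

In this section $E = V = [n]$ and the notation is that of Part A of Section
\ref{sec:ex}. Part A below computes all the ratios $Y_{v,U}$, Part B evaluates
the polynomial and Part C locates the boundary of $\sS$.

\medskip
\noindent
\textbf{A. The ratios}. For $v \in V$ with $\Gamma(v) = \{u_1 < \cdots < u_r\}$,
let
$$ \phi_v(F_1,\dots,F_r) \ = \ \{v\} \cup F_1 \cup \cdots \cup F_r, $$
defined when $F_j \cap A_j = \varnothing$ for every $j$. It is defined and
contained in $U$ exactly when $v \in U$ and $F_j \subseteq U \sm A_j$ for every
$j$. Thus $\phi_v$ is admissible and
\begin{equation} \label{eq:mult}
\lambda_U(\phi_v(f_1,\dots,f_r)) \ = \ \one_{v \in U} \prod_{j=1}^r
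\lambda_{U \sm A_j}(f_j).
\end{equation}
Given $p$ and $z$ with $|z_v| \le p_v$, consider the system
\begin{equation} \label{eq:sysA}
w_{v,0} = \delta_\varnothing, \qquad
w_{v,t} = \delta_\varnothing + p_v \, \phi_v(w_{u_1,t-1},\dots,w_{u_r,t-1})
\quad (1 \le t \le T).
\end{equation}
In the marked version, $p_v$ is replaced by $-z_v$. Comparing (\ref{eq:mult})
with (\ref{eq:rec}) shows that
\begin{equation} \label{eq:spec}
\lambda_U(w_{v,t}) = y^t_{v,U}(p), \qquad \lambda_U(w'_{v,t}) = y^t_{v,U}(-z).
\end{equation}
So the $n2^n$ unknowns at stage $t$ are the eigenvalues of $n$ walks.

\begin{proposition} \label{prop:ratios}
There is a randomized algorithm with the following properties. Its input consists
of $G$, parameters $\alpha, \eps, \delta$, a positive vector $p$ with $\tau_*(p)
\ge 1+\alpha$, and $z \in \CC^V$ with $|z_v| \le p_v$. It runs in time polynomial in
the input length, $1/\alpha$, $1/\eps$ and $\log(1/\delta)$. It outputs functions
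$f_v: 2^V \to \CC$, listed by their nonzero values, such that with probability at
least $1-\delta$,
$$ |\lambda_U(f_v) - Y_{v,U}(-z)| \ \le \ \eps \qquad \text{for all } v \in V
\text{ and } U \subseteq V. $$
\end{proposition}
\begin{proof}
Put
$$ s = \frac{\eps\alpha^2}{40n}, \qquad \eta = \frac{s\alpha}{8}, \qquad
T = \Big\lceil \frac{3}{\alpha} \log \frac{8}{\alpha\eps} \Big\rceil. $$
We first show that $f_v = \hw'_{v,T}$ has the required property for any
$\eta$-approximate solution of (\ref{eq:sysA}). Let $\tau_1 = 1+\alpha/2$. By
Lemma \ref{lem:Y} (i) and (ii),
\begin{equation} \label{eq:four}
y^t_{v,U}(\tau_1 p) \ \le \ Y_{v,U}(\tau_1 p) \ \le \ \frac{1+\alpha}{\alpha/2}
\ \le \ \frac{4}{\alpha}.
\end{equation}
Take all $s_g$ equal to $s$ in (\ref{eq:plus}), and let $\sigma = (1+s)^n$, so that
$\sigma \le 1+2ns \le \tau_1$. We claim that
\begin{equation} \label{eq:sigma}
\lambda_U(w^+_{v,t}) \ \le \ (1+s) \, y^t_{v,U}(\sigma p).
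\end{equation}
For $t=0$ this is an equality. If it holds for $t-1$, then by (\ref{eq:mult})
and $r \le n$ the left side is at most
$$ 1 + s + \one_{v \in U} \, \sigma p_v \prod_{j=1}^r y^{t-1}_{u_j, U \sm
A_j}(\sigma p) \ = \ s + y^t_{v,U}(\sigma p), $$
which proves the claim. In particular $\|w^+_{v,t}\| \le 8/\alpha$, so the
hypothesis of Theorem \ref{thm:main} holds.

The function $\psi(\tau) = y^T_{v,V}(\tau p)$ is nonnegative, increasing and
convex. Hence (\ref{eq:four}) and (\ref{eq:sigma}) give
$$ \|w^+_{v,T}\| - \|w_{v,T}\| \ \le \ s \psi(\sigma) + \psi(\sigma) - \psi(1)
\ \le \ \frac{4s}{\alpha} + \frac{2ns}{\alpha/2} \cdot \frac{4}{\alpha}
\ \le \ \frac{20ns}{\alpha^2} \ = \ \frac{\eps}{2}. $$
By Theorem \ref{thm:main} (ii) and (\ref{eq:spec}), $\lambda_U(f_v)$ is within
$\eps/2$ of $y^T_{v,U}(-z)$. Moreover, Lemma \ref{lem:Y} (i) and the inequality
$\log \tau_1 \ge \alpha/3$ give
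$$ |Y_{v,U}(-z) - y^T_{v,U}(-z)| \ \le \ \tau_1^{-T} \, Y_{v,U}(\tau_1 p) \ \le \
\frac{\eps}{2}. $$

It remains to compute an approximate solution. We store each $(\hw_{v,t},
\hw'_{v,t})$ as a mass together with a list of $N$ pairs $(F,\zeta)$, as in Lemma
\ref{lem:sample}. For $t=0$ the mass is one and all pairs are $(\varnothing,1)$.
Let $t \ge 1$. Suppose that the list for $(u_j,t-1)$ has mass $m_j$, and that $N_j$
of its entries have faces disjoint from $A_j$. The weight $\mu = \Phi_{v,t}(\hw)$
to be sampled has mass
$$ \|\mu\| \ = \ 1 + p_v \prod_{j=1}^r \frac{m_j N_j}{N}. $$
To draw one pair, return $(\varnothing,1)$ with probability $1/\|\mu\|$. Otherwise
choose, independently for each $j$, a uniform entry $(F_j,\zeta_j)$ among those
$N_j$ entries, and return
$$ \Big( \{v\} \cup F_1 \cup \cdots \cup F_r, \ -\frac{z_v}{p_v} \, \zeta_1
\cdots \zeta_r \Big). $$
This pair has the distribution required in Lemma \ref{lem:sample}. We choose $N$
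so that the lemma applies with $\eta/2$ and $\delta/(nT)$ in place of $\eta$ and
$\delta$.

To keep the numbers short, round the new mass, and the real and imaginary parts
of each new mark, towards zero to a multiple of $\eta/6$. The marks stay in the
unit disc. Since $\|\mu\| \ge 1$, each of the sums in (\ref{eq:close}) changes by
at most $(1+\sqrt{2})\eta\|\mu\|/6 \le \eta\|\mu\|/2$. Thus with probability at least
$1-\delta$ we obtain an $\eta$-approximate solution. In that event no stored mass
exceeds $8/\alpha$, by Theorem \ref{thm:main} (i), so we may stop with an arbitrary
output if one does. There are $nT$ steps, each consisting of $O(nN)$ operations on
subsets of $V$ and on numbers of polynomial length.
\end{proof}

\medskip
\noindent
\textbf{B. Evaluation}. A single run of the algorithm serves all induced
subgraphs of $G$.

\begin{theorem} \label{thm:poly}
Let $G$ be any graph and let $z \in \CC^V$. Assume that $Z_V$ has no zero in the
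closed polydisc with radii $(1+\alpha)|z_v|$. A randomized algorithm, running in
time polynomial in the input length, $1/\alpha$, $1/\eps$ and $\log(1/\delta)$,
produces a table from which a number $\widehat{Z}_U$ can be computed in polynomial
time for any $U \subseteq V$. With probability at least $1-\delta$,
$$ |\widehat{Z}_U - Z_U(z)| \ \le \ \eps \, |Z_U(z)| \qquad \text{for all } U
\subseteq V. $$
\end{theorem}
\begin{proof}
Delete the vertices with $z_v = 0$ and choose rational numbers $p_v$ with $|z_v|
\le p_v \le (1+\alpha/3)|z_v|$. Since $(1+\alpha/2)(1+\alpha/3) \le 1+\alpha$,
Theorem \ref{thm:SS} gives $\tau_*(p) \ge 1+\alpha/2$. Apply Proposition
\ref{prop:ratios} with $\alpha/2$ and $\eps/(8n)$ in place of $\alpha$ and $\eps$.
Let $\widehat{Z}_U$ be the result of substituting the estimates in the telescoping
product
$$ Z_U(z) \ = \ Q_U(-z) \ = \ \prod_{v \in U} Y_{v, U \cap [v]}(-z)^{-1}. $$
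By Lemma \ref{lem:Y} (ii), each ratio is known with relative error at most
$\eps/(4n)$, and so its inverse is known with relative error at most $\eps/(3n)$.
The relative error of the product is at most $e^{\eps/3} - 1 \le \eps$.
\end{proof}

\medskip
\noindent
\textbf{C. The boundary}. The next result makes no assumption on its input. The
slack needed in Proposition \ref{prop:ratios} is certified along the way by Lemma
\ref{lem:Y} (iii).

\begin{theorem} \label{thm:radius}
Let $G$ be any graph and let $p$ be any positive vector.
\begin{itemize}
\item[(i)] A randomized algorithm, running in time polynomial in the input length,
$1/\eps$ and $\log(1/\delta)$, outputs a number $\widehat{\tau}$ which satisfies
$\widehat{\tau} < \tau_*(p) \le (1+\eps)\widehat{\tau}$ with probability at least
$1-\delta$.
\item[(ii)] The cases $(1+\alpha)p \in \sS$ and $p \notin \sS$ can be
distinguished, with error probability at most $\delta$, in time polynomial in the
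input length, $1/\alpha$ and $\log(1/\delta)$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $S(\tau)$ denote the sum in Lemma \ref{lem:Y} (iii). For $0 < \tau < \tau_*$
that lemma reads
\begin{equation} \label{eq:S}
\frac{1}{S(\tau)} \ \le \ \frac{\tau_*}{\tau} - 1 \ \le \ \frac{n}{S(\tau)}.
\end{equation}
Put $L = \lceil n/\eps \rceil + 1$, $\beta = 1/(3L+3)$ and $\rho_j =
(1+\beta)^j/(2\sum_v p_v)$. For $j = 0, 1,\dots$, run Proposition \ref{prop:ratios}
for the vector $\rho_j p$, with $z = -\rho_j p$, slack $\beta$ and accuracy $1/n$.
Provided that
\begin{equation} \label{eq:inv}
\tau_*/\rho_j \ \ge \ 1+\beta,
\end{equation}
a successful run gives a real number $\widehat{S}_j$ within $1$ of $S(\rho_j)$. We
stop and output $\rho_j$ as soon as $\widehat{S}_j > L$.

Condition (\ref{eq:inv}) holds for $j=0$ by (\ref{eq:range}). Suppose that it holds
for $j$ and that run $j$ succeeds. If $\widehat{S}_j > L$, then $S(\rho_j) >
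n/\eps$, and (\ref{eq:S}) shows that the output is correct. Otherwise $S(\rho_j)
\le L+1$, and (\ref{eq:S}) gives $\tau_*/\rho_j \ge 1+3\beta \ge (1+\beta)^2$. Then
(\ref{eq:inv}) holds for $j+1$. By (\ref{eq:range}), condition (\ref{eq:inv}) forces
$j < J = \lceil 2\beta^{-1} \log (2n) \rceil$. We therefore make at most $J$ runs,
each with failure probability $\delta/J$. This proves (i). For (ii), take $\eps =
\alpha$ and test whether $\widehat{\tau} > 1$.
\end{proof}

\begin{example} \label{ex:roots}
Take $p = (1,\dots,1)$. By Theorem \ref{thm:SS} and Lemma \ref{lem:Y} (iii),
$-\tau_*$ is a zero of least modulus of the independence polynomial of $G$ in one
variable. Theorem \ref{thm:radius} approximates it for every graph, in time
polynomial in $n$ and $1/\eps$. The same then holds for the growth rate $1/\tau_*$
of the monoid generated by $V$ in which nonadjacent vertices commute \cite{CF}.
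If $G$ is the line graph of $H$, then $\tau_*^{-1/2}$ is the largest zero of the
matching polynomial of $H$. So this zero, too, can be approximated in time
polynomial in $1/\eps$; compare \cite{AOSS} for the estimation of largest zeros
from leading coefficients. \qed
\end{example}

\section{Applications to lattice animals}
\label{sec:appB}

In this section $d \ge 2$ is fixed, $n \ge 2$, and $E$ is the set of nonzero points
of $\ZZ^d$ whose coordinates are all less than $n$ in absolute value. A rooted
animal $A$ with at most $n$ cells is identified with the face $A \sm \{0\}$. The
single cell thus becomes the identity face. Part A sets up the system and Part B
draws the conclusions.

\medskip
\noindent
\textbf{A. Grafting}. Order the $2d$ neighbors of the origin. For such a neighbor
$x$ and faces $F_1, F_2$, put $B = x + (F_2 \cup \{0\})$ and
$$ \phi_x(F_1,F_2) \ = \ F_1 \cup B. $$
This is to be defined when the following three conditions hold:
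\begin{itemize}
\item[(a)] $B \subseteq E$;
\item[(b)] no point of $B$ is equal or adjacent to a point of $F_1$;
\item[(c)] no neighbor of the origin which precedes $x$ lies in $F_1 \cup B$.
\end{itemize}
Fix $U$ and one of the two faces. Each of the conditions (a)--(c) and $F_1 \cup B
\subseteq U$ then consists of requirements which do not involve the other face,
and of requirements that the other face avoid certain points. Hence $\phi_x$ is
admissible.

\begin{lemma} \label{lem:graft}
If $F_1, F_2$ are rooted animals with $i$ and $j$ cells and $\phi_x(F_1,F_2)$ is
defined, then it is a rooted animal with $i+j$ cells. Every rooted animal with
at least $2$ and at most $n$ cells arises in this way from exactly one triple
$(x,F_1,F_2)$.
\end{lemma}
\begin{proof}
The set $B$ is connected, contains the neighbor $x$ of the origin, and is disjoint
from $F_1 \cup \{0\}$ by (a) and (b). This gives the first assertion. For a given
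animal $A$, condition (c) forces $x$ to be the first neighbor of the origin in
$A$, and (b) forces $B$ to be the component of $x$ in $A \sm \{0\}$. With these
choices, $A \sm B$ and $B - x$ are rooted animals and (a)--(c) hold.
\end{proof}

We use one equation for each interval $[i,j]$ of integers in $[n]$, taken in order
of increasing length:
\begin{equation} \label{eq:sysB}
w_{[i,i]} = \delta_\varnothing, \qquad
w_{[i,j]} = \sum_{l=i}^{j-1} \sum_x \phi_x(w_{[i,l]}, w_{[l+1,j]}) \quad (i<j).
\end{equation}
By Lemma \ref{lem:graft}, $w_I$ is the indicator of the set of rooted animals with
$|I|$ cells. Its eigenvalue $\lambda_U(w_I)$ counts those which fit in $U \cup
\{0\}$. Intervals of equal length are kept separate in order to make the two
arguments of $\phi_x$ independent after sampling.

\begin{proposition} \label{prop:animals}
Let $\eta = \eps/(8dn^4)$. Every $\eta$-approximate solution of (\ref{eq:sysB})
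satisfies
$$ \big| \, \|\hw_I\| - k a_k \big| \ \le \ \eps \, k a_k $$
for every interval $I$, where $k = |I|$.
\end{proposition}
\begin{proof}
In (\ref{eq:plus}) take $s_I = s_k = 2\eta k a_k$, and let $R(X) = X + \sum_{k=1}^n
s_k X^k$. We claim that $w^+_I$ is supported on rooted animals, and that its
value on a rooted animal with $m \le n$ cells is the coefficient of $X^k$ in
$R(X)^m$. For $m=1$ this is immediate, since $\phi_x$ never takes the value
$\varnothing$. For $m \ge 2$ it follows by induction from Lemma \ref{lem:graft},
because the sum over $l$ in (\ref{eq:sysB}) is the convolution of the coefficients
for the two parts.

Write $R(X) = X (1 + \sum_{l=0}^{n-1} s_{l+1} X^l)$. By Lemma \ref{lem:a} (ii), we
have $s_{l+1} \le \theta a_l$ for $0 \le l < n$, where $\theta = 4dn^2\eta$.
Therefore
$$ \|w^+_I\| \ \le \ \sum_{m=1}^k m a_m \sum_{j=0}^m \binom{m}{j} \theta^j
\sum_{l_1 + \cdots + l_j = k-m} a_{l_1} \cdots a_{l_j}. $$
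Lemma \ref{lem:a} (i) gives $m a_m a_{l_1} \cdots a_{l_j} \le k a_k$ in every term.
For given $j$, the sequence $(l_1,\dots,l_j)$ determines $m$ and takes at most
$n^j$ values. Since $\binom{m}{j} \le n^j/j!$, we conclude that
$$ \|w^+_I\| \ \le \ k a_k \, e^{\theta n^2} \ = \ k a_k \, e^{\eps/2} \ \le \
(1+\eps) \, k a_k. $$
In particular $\eta \|w^+_I\| \le s_I$. The result follows from Theorem
\ref{thm:main} (ii) with $U = E$.
\end{proof}

\medskip
\noindent
\textbf{B. Counting and sampling}. We can now prove the assertions of Example
\ref{ex:animals}.

\begin{theorem} \label{thm:animals}
For every fixed $d \ge 2$ there are randomized algorithms for the following tasks.
\begin{itemize}
\item[(i)] Estimate $a_n$ with relative error at most $\eps$ and failure
probability at most $\delta$, in time polynomial in $n$, $1/\eps$ and
$\log(1/\delta)$.
\item[(ii)] Generate an animal with $n$ cells whose law, up to translation, is
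within $\eps$ of uniform in total variation, in time polynomial in $n$ and $1/\eps$.
\item[(iii)] Estimate $\kappa_d$ with relative error at most $\eps$ and failure
probability at most $\delta$, in time polynomial in $1/\eps$ and $\log(1/\delta)$.
\end{itemize}
\end{theorem}
\begin{proof}
Let $\eta$ be as in Proposition \ref{prop:animals} and choose $N$ as in Lemma
\ref{lem:sample}, with failure probability $\delta/n^2$. Since $|E| \le (2n)^d$,
the number $N$ is polynomially bounded. Set $\hw_{[i,i]} = \delta_\varnothing$. For
each longer interval $I$, write out $\mu_I = \Phi_I(\hw)$, which has at most
$2dnN^2$ terms. Form $\hw_I$ from $N$ independent draws as in the lemma, using fresh
randomness; if $\mu_I = 0$, put $\hw_I = 0$. By induction on $k = |I|$, the values
of $\hw_I$ are integer multiples of $N^{1-k}$ and $\|\hw_I\| \le (2dn)^{k-1}$. So
exact arithmetic takes polynomial time. With probability at least $1-\delta$ the
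result is an $\eta$-approximate solution. The estimate $\|\hw_{[1,n]}\|/n$ then
proves (i).

For (ii), note that $\hw_I$ is supported on rooted animals with $|I|$ cells and
depends only on the randomness used for subintervals of $I$. Hence $\hw_{[i,l]}$
and $\hw_{[l+1,j]}$ are independent. Bilinearity and Lemma \ref{lem:sample} give
$\EE \hw_I = w_I$ by induction. Write $\hw = \hw_{[1,n]}$ and output a draw from
$\hw/\|\hw\|$, or a fixed animal if $\hw = 0$. Assume that $\eps \le 1/2$, and let
$\Omega$ be the event that $\|\hw\| \ge (1-\eps) n a_n$, which has probability at
least $1-\delta$. For each rooted animal $F$ with $n$ cells,
$$ P(\text{the output is } F \text{ and } \Omega \text{ occurs}) \ \le \
\frac{\EE \, \hw(F)}{(1-\eps) \, n a_n} \ \le \ \frac{1+2\eps}{n a_n}. $$
The output is therefore within $2\eps + \delta$ of uniform on rooted animals. Each
translation class contains exactly $n$ rooted animals. Replacing both $\eps$ and
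$\delta$ by $\eps/3$ proves (ii).

For (iii), let $K_m = \max_{m \le k \le 4dm} a_k^{1/k}$. Lemma \ref{lem:a} gives
$$ K_m \ \le \ \kappa_d \ \le \ \big( C (4dm)^3 \big)^{1/m} K_m. $$
The factor on the right is at most $1+\eps/2$ for some $m = O(\eps^{-1}
\log(2/\eps))$, and $K_m$ can be estimated with relative error $\eps/4$ by (i).
\end{proof}

\section{Lattice trees}
\label{sec:trees}

The argument of Section \ref{sec:appB} uses only an admissible grafting operation
with unique factorization, together with Lemma \ref{lem:a}. We illustrate this
with one more family. A \emph{lattice tree} is a finite subgraph of $\ZZ^d$ which
is a tree. Its size is its number of vertices.

\begin{proposition} \label{prop:trees}
Theorem \ref{thm:animals} holds with lattice trees in place of animals.
\end{proposition}
\begin{proof}
The proof of Lemma \ref{lem:a} applies to trees, provided that the two trees in
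part (i) are joined by an edge. Let $E$ consist of the nonzero vertices and all the
edges of the box used in Section \ref{sec:appB}. Identify a tree through the origin
with the set of its edges and nonzero vertices. Given $x, F_1, F_2$, let $B$
consist of $x + (F_2 \cup \{0\})$ and the edge $\{0,x\}$. Define $\phi_x(F_1,F_2) =
F_1 \cup B$ whenever $B \subseteq E$, $B \cap F_1 = \varnothing$ and $F_1$ contains
no edge $\{0,y\}$ with $y$ preceding $x$. This operation is admissible for the
same reason as before. Cutting the first edge at the origin shows that Lemma
\ref{lem:graft} holds. The proofs of Proposition \ref{prop:animals} and Theorem
\ref{thm:animals} now apply without change.
\end{proof}

\begin{remark}
The results have three limitations. First, the exponents in our running times
are large, and we claim no new numerical bound on $\kappa_2$. Second, randomness
enters through Lemma \ref{lem:sample}, and we do not know whether Theorems
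\ref{thm:poly} and \ref{thm:radius} have deterministic counterparts. Third, the
method does not settle the corresponding problem for self-avoiding walks. Their
numbers $c_k$ satisfy the reverse of Lemma \ref{lem:a} (i). What would be needed
is a polynomial upper bound on $c_i c_j/c_{i+j}$, which is the hypothesis already
used by Randall and Sinclair \cite{RS}. \qed
\end{remark}

\end{document}
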